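\documentclass[reprint,prl,notitlepage,twocolumn,aps,floatfix]{revtex4-1}

\usepackage{amsmath,amssymb,amsthm,bm,braket}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title{Nearly Optimal Learning of Continuous-Variable Quantum States}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The characteristic function of a bosonic state can be estimated at $M$ points to accuracy $\epsilon$ from $O(\epsilon^{-4}\log M)$ copies if the state has reflection symmetry, and from $O(\epsilon^{-2}\log^2M)$ copies in general. Neither result reaches the classical rate $\epsilon^{-2}\log M$. Here we show that this rate is attainable for every $k$-mode state up to a factor $\log^2[k\log(R+\ee)/\epsilon]$, where $R$ is the radius of a ball containing the points. No symmetry, reflected copy or energy bound is needed. When the energy is polynomial in $k$, the entire characteristic function can be learned from $\tilde O(k/\epsilon^2)$ copies, which is optimal up to logarithms. The method also performs shadow tomography of arbitrary observables in dimension $d$ with $O(\epsilon^{-2}\log M\,\log^2[\log(\ee d)/\epsilon])$ copies. The measurements are collective, and we do not claim that they can be implemented efficiently.
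\end{abstract}

\maketitle

{\em Introduction.}
Continuous-variable (CV) systems describe optical fields, microwave cavities and the motion of trapped ions~\cite{weedbrook}. Their states are often probed through the characteristic function, which collects the expectation values of the displacement operators~\cite{fluhmann}. Displacements in different directions need not commute. A copy of the state spent on one phase-space point may therefore be useless for another, and the basic question is how many copies are needed for $M$ points.

Wu, Zhu, Chiribella and Liu~\cite{wu} showed that $O(\epsilon^{-4}\log(M/\delta))$ copies give accuracy $\epsilon$ with failure probability $\delta$, provided that the state has a known reflection symmetry. The symmetry can be traded for a supply of reflected copies~\cite{king,coroi}. Without either resource, measurements on a few copies at a time are inefficient~\cite{king,coroi,subramanian}. For unrestricted states one can turn to shadow tomography~\cite{aaronson}, where the best dimension-independent bound is $O(\epsilon^{-2}\log M\log(M/\delta))$~\cite{jhl,gpstw}. Commuting observables, by contrast, require only $O(\epsilon^{-2}\log M)$ copies at fixed confidence. The remaining factors $\epsilon^{-2}$ and $\log M$ are substantial. On a phase-space grid, for example, $\log M$ is at least proportional to the number of modes.

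In this paper, we replace these factors by the square of a logarithm of the number of modes and of the inverse accuracy. The result holds for all states. Its proof maintains a finite-dimensional hypothesis state and improves it in rounds. In earlier algorithms of this kind, an update lowers the relative entropy to the target by a fixed amount. Our updates halve the scale of this relative entropy, so exponentially fewer of them are needed. As an application, we determine up to logarithms the cost of learning the whole characteristic function of a state with polynomially bounded energy.

\medskip

{\em Background.}
In shadow tomography, one estimates $M$ given observables of norm at most one on a $d$-dimensional system~\cite{aaronson}. At fixed confidence, the best known bounds are $O(\epsilon^{-2}\log M)$ when $\epsilon\lesssim1/d$~\cite{psw}, $\tilde O(\epsilon^{-3}\log M\sqrt{\log d})$, due to Chen, O'Donnell, Pelecanos and Wright~\cite{copw}, and $O(\epsilon^{-2}\log^2M)$. The last bound was found by Jeronimo, Huang and Liu~\cite{jhl} and by Grewal {\em et al.}~\cite{gpstw}, whose works are the closest to ours. They draw the state from a known prior, apply variants of the pretty good measurement, and remove the prior by a minimax argument that goes back to Ref.~\cite{harrow}. We adopt this framework. The difference lies in how the outcomes of successive measurements are combined.

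Consider $k$ modes with annihilation operators $\hat a_1,\dots,\hat a_k$. For $\bm\alpha\in\mathbb C^k$, let $D(\bm\alpha)=\exp\sum_l(\alpha_l\hat a_l^\dagger-\bar\alpha_l\hat a_l)$, and let $|\bm\alpha|$ be the Euclidean norm. We use the convention $C_\rho(\bm\alpha)=\tr[\rho D(-\ii\bm\alpha)]$ of Ref.~\cite{wu}. The mean photon number of $\rho$ is $\sum_l\tr[\rho\,\hat a_l^\dagger\hat a_l]$. Logarithms are natural unless a base is shown, and $S(\tau\|\sigma)=\tr[\tau(\log\tau-\log\sigma)]$ denotes the relative entropy of states or of probability vectors. Throughout, $M\ge2$ and $0<\epsilon,\delta\le1/2$.

A {\em signed list} is a list of Hermitian operators $O_1,\dots,O_m$ of norm at most one, with $m$ even and $O_{j+m/2}=-O_j$ for $j\le m/2$. We write $\bm\theta(\rho)$ for the vector with entries $\tr[O_j\rho]$. The real and imaginary parts of $M$ displacement operators $D(-\ii\bm\alpha_i)$, taken with both signs, form a signed list with $m=4M$. Our task is to estimate the corresponding vector $\bm\theta(\rho)$ in the maximum norm.

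\medskip

{\em Nearly optimal estimation of the characteristic function.}
The main result places no condition on the state.

\begin{thm}\label{thm}
Let $\bm\alpha_1,\dots,\bm\alpha_M\in\mathbb C^k$ satisfy $|\bm\alpha_i|\le R$, and set $\Lambda=\log[k\log(R+\ee)/\epsilon]$. There is a measurement on
\begin{equation}\label{eq:main}
N=O\!\left(\frac{\Lambda^2\log M}{\epsilon^2}\,\log\frac1\delta\right)
\end{equation}
copies whose outputs $\widehat C_1,\dots,\widehat C_M$ obey ${\sf Prob}(\max_i|\widehat C_i-C_\rho(\bm\alpha_i)|>\epsilon)\le\delta$ for every $k$-mode state $\rho$. The implied constant is universal.
\end{thm}

The proof has three ingredients. The first supplies a finite-dimensional space of hypotheses. A {\em model} consists of a signed list $A_1,\dots,A_m$ on a finite-dimensional space and a full-rank state $\sigma_0$ on that space. Let $\bm a(\tau)$ be the vector with entries $\tr[A_j\tau]$. We say that the model {\em $(\eta,K)$-fits} $\rho$ if some state $\tau$ satisfies
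\begin{equation}\label{eq:fit}
\|\bm\theta(\rho)-\bm a(\tau)\|_\infty\le\eta,\qquad S(\tau\|\sigma_0)\le K .
\end{equation}
The learner knows the model but not $\tau$.

\begin{lemma}\label{lem:model}
In the setting of Theorem~\ref{thm}, let $0<\eta<1$ and $L=1+\lfloor5R^2/\eta\rfloor$. Single-copy measurements on $\lceil18\eta^{-2}\log(12m)\rceil$ copies of any state $\rho$ select one of finitely many models, which $(\eta,k\log L)$-fits $\rho$ with probability at least $11/12$.
\end{lemma}

To obtain the model, we locate each copy coarsely in phase space. This measurement barely changes $C_\rho$ inside the ball of radius $R$, but it leaves the copy in a known subspace of dimension $L^k$. The model is the direct sum of these subspaces. They are chosen by the data, so no energy bound is needed.

The second ingredient concerns a state $\rho_X$ drawn from a known finite ensemble $\{p_x,\rho_x\}$ of finite-rank states. Write $\bm\theta_x=\bm\theta(\rho_x)$ and $\bar\rho_\ell=\sum_xp_x\rho_x^{\otimes\ell}$ for $\ell\ge0$. On the support of $\bar\rho_\ell$, the operators
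\begin{equation}\label{eq:povm}
\Pi_x=\int_0^\infty(\bar\rho_\ell+u)^{-1}\,p_x\rho_x^{\otimes\ell}\,(\bar\rho_\ell+u)^{-1}\,\dd u
\end{equation}
form a measurement on $\ell$ copies, whose outcome we call $X_\ell$. This variant of the pretty good measurement arises from the universal recovery map of Refs.~\cite{junge,sutter}. It was brought to shadow tomography in Ref.~\cite{jhl}, where its bias was bounded by $O(\sqrt{\log m/n})$ using $n$ copies. We show that a weighted bias decays as $1/n$, independently of $m$, when the weights are stable under the replacement of $X$ by $X_\ell$.

\begin{lemma}\label{lem:bias}
The pairs $(X,X_\ell)$ and $(X_\ell,X)$ have the same distribution. Moreover, let $\bm w_x$ be strictly positive probability vectors on $\{1,\dots,m\}$, and define
\begin{equation}\label{eq:bias}
B_\ell=\EE\,\bm w_X\cdot(\bm\theta_X-\bm\theta_{X_\ell}).
\end{equation}
Suppose that, for some $\lambda>0$ and all $\ell\ge0$,
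\begin{equation}\label{eq:stable}
\EE\,S(\bm w_X\|\bm w_{X_\ell})\le\lambda B_\ell .
\end{equation}
Then for every integer $n\ge1$ there is an $\ell<2n$ with $B_\ell\le2\lambda/n$.
\end{lemma}

A small bias does not make any single outcome accurate for all observables. Refs.~\cite{jhl,gpstw} bridge this gap by amplification, which costs their second factor of $\log M$. Our third ingredient uses a number of rounds that does not depend on $m$.

\begin{lemma}\label{lem:learn}
Fix a signed list on a separable Hilbert space, a model, and numbers $0<\eta<1$ and $K\ge0$. Set
\begin{equation}\label{eq:Tn}
T=\lceil\log_2(2+K/\eta^2)\rceil,\qquad n=\lceil4T\eta^{-2}\log m\rceil .
\end{equation}
There is a measurement on $2nT$ copies whose output satisfies $\EE\|\widehat{\bm\theta}-\bm\theta(\rho)\|_\infty\le7\eta$ for every state $\rho$ that the model $(\eta,K)$-fits.
\end{lemma}

The idea is to score a hypothesis $\sigma$ by the potential
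\begin{equation}\label{eq:potential}
V_\beta(\bm\theta,\sigma)=\min_\tau\left\{\Phi\big(\bm\theta-\bm a(\tau)\big)+\frac{S(\tau\|\sigma)}{\beta}\right\},
\end{equation}
where $\beta>0$ and $\Phi(\bm r)=\lambda^{-1}\log\sum_j\ee^{\lambda r_j}$ is a smoothed maximum~\cite{nesterov}. Minimizations of this type are familiar from proximal methods~\cite{censor} and from the online learning of quantum states~\cite{online}. For each candidate $x$, let $\tau_x$ be the minimizer at $\bm\theta=\bm\theta_x$, and let $\bm w_x$ be the gradient of $\Phi$ there. The symmetry between $X$ and $X_\ell$ leads to the identity
\begin{equation}\label{eq:identity}
\frac{\EE\,S(\tau_X\|\tau_{X_\ell})}{\beta}+\frac{\EE\,S(\bm w_X\|\bm w_{X_\ell})}{\lambda}=B_\ell .
\end{equation}
It is used twice. Dropping the first term gives condition~(\ref{eq:stable}), so Lemma~\ref{lem:bias} makes $B_\ell$ small. Dropping the second then shows that the known state $\tau_{X_\ell}$ is close to the unknown state $\tau_X$ on the scale set by $\beta$. We can therefore take $\tau_{X_\ell}$ as the next hypothesis and halve $\beta$, while the expected potential grows by at most $4\lambda/n$. The potential is initially $O(\eta)$ if $\beta$ starts at order $K/\eta$. It bounds the largest error once $\beta$ has fallen to order $\eta$, which takes $T$ rounds.

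Theorem~\ref{thm} follows by applying Lemma~\ref{lem:learn} to the model of Lemma~\ref{lem:model} and taking medians over $O(\log(1/\delta))$ runs. All proofs are given in the appendix.

Other models give further results. A finite-dimensional system can serve as its own model.

\begin{cor}\label{cor:finite}
Any $M$ observables of norm at most one on a $d$-dimensional system can be estimated simultaneously to accuracy $\epsilon$, with failure probability at most $\delta$, from
\[
O\!\left(\frac{\log M}{\epsilon^2}\,\log^2\frac{\log(\ee d)}{\epsilon}\,\log\frac1\delta\right)
\]
copies.
\end{cor}

For instance, all Pauli expectation values of $k$ qubits can be estimated at fixed confidence from $O(k\epsilon^{-2}\log^2(k/\epsilon))$ copies. The earlier bounds are $O(k/\epsilon^4)$~\cite{hkp}, $\tilde O(k^{3/2}/\epsilon^3)$~\cite{copw} and $O(k^2/\epsilon^2)$~\cite{jhl,gpstw}. For CV states, a bound on the total photon number removes the dependence on both $k$ and $R$.

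\begin{cor}\label{cor:photon}
For states with mean photon number at most $E$, Theorem~\ref{thm} holds for arbitrary points with $\Lambda$ replaced by $\log[(E+1)\log(\ee M)/\epsilon]$.
\end{cor}

These statements concern the number of copies only. As in Refs.~\cite{jhl,gpstw}, the final measurement comes from a minimax theorem, and we have no efficient circuit for it. A polynomial-time algorithm for qubit observables with $O(\epsilon^{-2}\log^5M)$ copies was given in Ref.~\cite{li}.

\medskip

{\em Comparison with other approaches.}
At fixed confidence, Eq.~(\ref{eq:main}) is within a factor $O(\Lambda^2)$ of the optimum. This follows from a standard argument based on Fano's inequality, similar to the one in Ref.~\cite{aaronson}.

\begin{proposition}\label{prop}
Let $k\ge1$, $M\ge3$ and $\epsilon\le1/6$. There are $M$ points in the unit ball of $\mathbb C^k$ at which estimating $C_\rho$ to accuracy $\epsilon$, with success probability $2/3$, requires $\Omega(\epsilon^{-2}\log M)$ copies. This holds for arbitrary measurements, and even for states with reflection symmetry. If $M\le(3^k-1)/2$, the states can be taken to have mean photon number at most $\pi^2k^2$.
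\end{proposition}

\begin{table}[t]
\caption{Number of copies divided by $\epsilon^{-2}\log M$, at fixed confidence. The bound of Refs.~\cite{jhl,gpstw} is stated in finite dimension but does not depend on $d$.}
\label{tab}
\begin{ruledtabular}
\begin{tabular}{lll}
Result & Setting & Overhead\\
\hline
Ref.~\cite{wu} & CV, reflection symmetry & $O(\epsilon^{-2})$\\
Ref.~\cite{copw} & dimension $d$ & $\tilde O(\sqrt{\log d}/\epsilon)$\\
Refs.~\cite{jhl,gpstw} & any dimension & $O(\log M)$\\
Theorem~\ref{thm} & CV, any state & $O(\Lambda^2)$\\
Corollary~\ref{cor:finite} & dimension $d$ & $O(\log^2[\log(\ee d)/\epsilon])$
\end{tabular}
\end{ruledtabular}
\end{table}

Table~\ref{tab} compares the overheads above this lower bound. Corollary~\ref{cor:finite} replaces the overhead of Ref.~\cite{copw} by the square of its logarithm. Theorem~\ref{thm} improves on Refs.~\cite{jhl,gpstw} whenever $\Lambda^2\ll\log M$. For example, if $M\ge2^k$ and both $\log(R+\ee)$ and $1/\epsilon$ are at most polynomial in $k$, the overhead falls from order $k$ or more to $O(\log^2k)$. Relative to Ref.~\cite{wu}, the theorem removes the symmetry assumption and improves the dependence on the accuracy from $\epsilon^{-4}$ to $\epsilon^{-2}\log^2(1/\epsilon)$.

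The earlier bounds remain better in some regimes. Those of Refs.~\cite{wu,jhl,gpstw} are entirely independent of $k$ and $R$, and they involve $\delta$ only through $\log(M/\delta)$. At fixed confidence, Ref.~\cite{wu} is preferable for symmetric states when $\epsilon\Lambda\gg1$, Refs.~\cite{jhl,gpstw} when $\log M\ll\Lambda^2$, and Ref.~\cite{psw} when $\epsilon\lesssim1/d$.

\section{Application: the entire characteristic function}

The characteristic function of a state with bounded energy decays at infinity and cannot vary too quickly. It is therefore determined to accuracy $\epsilon$ by its values on a finite net. The net has exponentially many points in $k$, which is the regime where Theorem~\ref{thm} gains most.

\begin{cor}\label{cor:uniform}
There is a measurement on
\[
O\!\left(\frac{k}{\epsilon^2}\,\log\frac{E+1}{\epsilon}\,\log^2\frac{k\log(E+\ee)}{\epsilon}\,\log\frac1\delta\right)
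\]
copies which, for every $k$-mode state $\rho$ with mean photon number at most $E$, outputs a function $\widehat C$ such that $\sup_{\bm\alpha\in\mathbb C^k}|\widehat C(\bm\alpha)-C_\rho(\bm\alpha)|\le\epsilon$ with probability at least $1-\delta$.
\end{cor}

Suppose that $k\ge2$, $\epsilon\le1/6$ and $\pi^2k^2\le E\le{\rm poly}(k)$. By Proposition~\ref{prop} with $M=(3^k-1)/2$, the optimal number of copies at success probability $2/3$ then lies between $\Omega(k/\epsilon^2)$ and $O(k\epsilon^{-2}\log^3(k/\epsilon))$. On the same net, Refs.~\cite{jhl,gpstw} give $\tilde O(k^2/\epsilon^2)$.

The function $\widehat C$ also predicts observables chosen after the experiment. Let $O=\int D(-\ii\bm\alpha)\,\dd\nu(\bm\alpha)$, where $\nu$ is a complex measure of total variation $\|\nu\|$. Then $\int\widehat C\,\dd\nu$ is within $\epsilon\|\nu\|$ of $\tr[O\rho]$, simultaneously for all $\nu$. Examples with $\|\nu\|=1$ include $\cos\hat Q$ and $\exp(-\hat Q^2)$, for any real linear combination $\hat Q$ of the quadratures.

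\medskip

{\em Discussion and conclusions.}
We have shown that the noncommutativity of displacements increases the cost of estimating a characteristic function by at most a factor $O(\Lambda^2)$ at fixed confidence. In the worst case, reflection symmetry can therefore save at most this factor once collective measurements are allowed, although it makes the measurements much simpler. We do not know whether the factor $\Lambda^2$ can be removed, or whether $\log M\log(1/\delta)$ can be replaced by $\log(M/\delta)$. It also remains open whether the same number of copies can be reached with efficient circuits.

\begin{thebibliography}{99}
\bibitem{weedbrook} C. Weedbrook {\em et al.}, Gaussian quantum information, Rev. Mod. Phys. {\bf 84}, 621 (2012).
\bibitem{fluhmann} C. Fl\"uhmann and J. P. Home, Direct characteristic-function tomography of quantum states of the trapped-ion motional oscillator, Phys. Rev. Lett. {\bf 125}, 043602 (2020).
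\bibitem{wu} Y.-D. Wu, Y. Zhu, G. Chiribella, and N. Liu, Efficient learning of continuous-variable quantum states, arXiv:2303.05097.
\bibitem{king} R. King, K. Wan, and J. McClean, Exponential learning advantages with conjugate states and minimal quantum memory, arXiv:2403.03469.
\bibitem{coroi} E. Coroi and C. Oh, Exponential advantage in continuous-variable quantum state learning, arXiv:2501.17633.
\bibitem{subramanian} M. Subramanian, H. Kwon, and L. Jiang, Quantum channel learning with limited parallel access, arXiv:2608.05307.
\bibitem{aaronson} S. Aaronson, Shadow tomography of quantum states, in {\em Proceedings of STOC} (2018).
\bibitem{jhl} F. G. Jeronimo, Q. Huang, and L. Liu, Dimension-free polylogarithmic quantum shadow tomography, arXiv:2608.06345.
\bibitem{gpstw} S. Grewal, A. Pelecanos, J. Spilecki, E. Tang, and J. Wright, Pretty good shadow tomography, arXiv:2610.06781.
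\bibitem{psw} A. Pelecanos, J. Spilecki, and J. Wright, The debiased Keyl's algorithm: a new unbiased estimator for full state tomography, preprint (2025).
\bibitem{copw} S. Chen, R. O'Donnell, A. Pelecanos, and J. Wright, Online shadow tomography matching the classical bounds, arXiv:2607.29686.
\bibitem{harrow} A. W. Harrow and A. Winter, How many copies are needed for state discrimination?, IEEE Trans. Inf. Theory {\bf 58}, 1 (2012).
\bibitem{junge} M. Junge, R. Renner, D. Sutter, M. M. Wilde, and A. Winter, Universal recovery maps and approximate sufficiency of quantum relative entropy, Ann. Henri Poincar\'e {\bf 19}, 2955 (2018).
\bibitem{sutter} D. Sutter, M. Berta, and M. Tomamichel, Multivariate trace inequalities, Commun. Math. Phys. {\bf 352}, 37 (2017).
\bibitem{nesterov} Yu. Nesterov, Smooth minimization of non-smooth functions, Math. Program. {\bf 103}, 127 (2005).
\bibitem{censor} Y. Censor and S. A. Zenios, Proximal minimization algorithm with $D$-functions, J. Optim. Theory Appl. {\bf 73}, 451 (1992).
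\bibitem{online} S. Aaronson, X. Chen, E. Hazan, S. Kale, and A. Nayak, Online learning of quantum states, in {\em Proceedings of NeurIPS} (2018).
\bibitem{hkp} H.-Y. Huang, R. Kueng, and J. Preskill, Information-theoretic bounds on quantum advantage in machine learning, Phys. Rev. Lett. {\bf 126}, 190505 (2021).
\bibitem{li} D. Li, The one and the many: polynomial-time shadow tomography, arXiv:2612.32995.
\bibitem{watrous} J. Watrous, {\em The Theory of Quantum Information} (Cambridge University Press, 2018).
\bibitem{davies} E. B. Davies, {\em Quantum Theory of Open Systems} (Academic Press, 1976).
\end{thebibliography}

\appendix

\section{Preliminaries on displacements and relative entropy}

We collect the standard facts used below. Displacements multiply according to
\begin{equation}\label{eq:weyl}
D(\bm\gamma)D(\bm\xi)=\ee^{\ii\,{\rm Im}(\bm\gamma\cdot\bar{\bm\xi})}D(\bm\gamma+\bm\xi).
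\end{equation}
In particular, conjugations by different displacements commute. For every finite-rank operator $Z$,
\begin{equation}\label{eq:twirl}
\int_{\mathbb C^k}D(\bm v)ZD(\bm v)^\dagger\,\frac{\dd^{2k}\bm v}{\pi^k}=\tr[Z]\,I ,
\end{equation}
where the integral is understood through its expectation values in states.

The next three facts are needed only in finite dimension~\cite{watrous}. First, $S(\tau\|\sigma)$ does not increase when the same channel acts on both arguments. This data-processing inequality does not require $\sigma$ to be normalized. Second, Pinsker's inequality states that $\|\tau-\sigma\|_1^2\le2S(\tau\|\sigma)$ for states. Third, the logarithm is operator concave, and its derivative at $P>0$ is
\[
\mathcal T_P(Z)=\int_0^\infty(P+u)^{-1}Z(P+u)^{-1}\,\dd u .
\]
The map $\mathcal T_P$ is positive and $\mathcal T_P(P)=I$. Concavity gives, for $Q>0$,
\begin{equation}\label{eq:tangent}
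\log Q-\log P\le\mathcal T_P(Q-P).
\end{equation}

Finally, by Hoeffding's inequality, the average of $N$ independent variables taking values in an interval of length $b$ exceeds its mean by $s$ or more with probability at most $\ee^{-2Ns^2/b^2}$.

\section{Proof of Lemma 1}

We use a covariant phase-space instrument~\cite{davies} with a seed of finite rank. On one mode, define
\begin{align*}
f&=c\sum_{u=0}^{L-1}(L-u)\ket u\!\bra u,\\
c^{-2}&=L(L+1)(2L+1)/6,
\end{align*}
where $\ket u$ are the Fock states. Then $\tr f^2=1$. Put $F=f^{\otimes k}$ and $F_{\bm v}=D(\bm v)FD(\bm v)^\dagger$. By Eq.~(\ref{eq:twirl}), the $F_{\bm v}$ are the Kraus operators of a measurement. Its outcome $\bm v$ has density $\pi^{-k}\tr[F_{\bm v}\rho F_{\bm v}]$. The post-measurement state $\rho_{\bm v}\propto F_{\bm v}\rho F_{\bm v}$ is supported on the range of $F_{\bm v}$, which has dimension $L^k$.

We first bound the average disturbance. For $W=D(\bm\gamma)$, commutativity of the conjugations gives
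\[
F_{\bm v}WF_{\bm v}W^\dagger=D(\bm v)\,FWFW^\dagger\,D(\bm v)^\dagger .
\]
Integrating with Eq.~(\ref{eq:twirl}) and multiplying by $W$ on the right, we find
\begin{equation}\label{eq:damping}
\EE\,\tr[W\rho_{\bm v}]=\tr[W\rho]\prod_{l=1}^kg(\gamma_l),
\end{equation}
where
\begin{align*}
g(\gamma)&=\tr[fD(\gamma)fD(\gamma)^\dagger]\\
&=1-\tfrac12\|D(\gamma)fD(\gamma)^\dagger-f\|_2^2 .
\end{align*}
The first expression shows that $g\ge0$, and the second that $g\le1$. Let $G=\gamma\hat a^\dagger-\bar\gamma\hat a$. Integrating the derivative of $\ee^{sG}f\ee^{-sG}$ over $0\le s\le1$ gives $\|D(\gamma)fD(\gamma)^\dagger-f\|_2\le\|[G,f]\|_2$. The nonzero entries of $[G,f]$ connect $\ket u$ and $\ket{u+1}$ for $0\le u<L$, and have modulus $c|\gamma|\sqrt{u+1}$. Hence
\[
\|[G,f]\|_2^2=c^2|\gamma|^2L(L+1)=\frac{6|\gamma|^2}{2L+1}.
\]
For $|\bm\gamma|\le R$, it follows that
\[
0\le1-\prod_lg(\gamma_l)\le\sum_l[1-g(\gamma_l)]\le\frac{3R^2}{2L+1}\le\frac\eta3 .
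\]
Taking real and imaginary parts in Eq.~(\ref{eq:damping}), we obtain $\|\EE\,\bm\theta(\rho_{\bm v})-\bm\theta(\rho)\|_\infty\le\eta/3$.

Now measure $N_0=\lceil18\eta^{-2}\log(12m)\rceil$ copies, with outcomes $\bm v_1,\dots,\bm v_{N_0}$. Let $P_s$ project onto the range of $F_{\bm v_s}$. On the external direct sum of these ranges, define
\[
A_j=\bigoplus_sP_sO_jP_s,\quad\sigma_0=\frac{I}{N_0L^k},\quad\tau=\frac1{N_0}\bigoplus_s\rho_{\bm v_s}.
\]
The entropy of $\tau$ is at least $\log N_0$, so $S(\tau\|\sigma_0)\le k\log L$. The vector $\bm a(\tau)$ is the average of the independent vectors $\bm\theta(\rho_{\bm v_s})\in[-1,1]^m$. By Hoeffding's inequality and a union bound over the signed list, it is within $\eta/3$ of its mean in the maximum norm, except with probability $m\ee^{-N_0\eta^2/18}\le1/12$.

It remains to make the number of models finite. Identify the range of $P_s$ with that of $F$ by means of $D(\bm v_s)$. All possible lists $(A_j)$ then act on one finite-dimensional space, on which the signed lists form a compact set. Replace $(A_j)$ by a member of a fixed finite net of this set, changing each $A_j$ by at most $\eta/3$ in operator norm. The three errors sum to at most $\eta$. \qed

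\section{Proof of Lemma 2}

We restrict to the finite-dimensional span of the supports of the $\rho_x$, and discard labels with $p_x=0$. For $\ell=0$, every tensor power is the scalar $1$. Since $\Pi_x=\mathcal T_{\bar\rho_\ell}(p_x\rho_x^{\otimes\ell})$, the $\Pi_x$ are positive and sum to the identity on the support of $\bar\rho_\ell$. The measurement can be completed arbitrarily outside this support. The joint probability $\tr[p_x\rho_x^{\otimes\ell}\Pi_{x'}]$ is symmetric in $x$ and $x'$ by cyclicity of the trace. This proves the first claim.

For the second, introduce a variable $J$ with distribution $\bm w_X$, independent of the measurement outcome given $X$. Let $q_j={\sf Prob}(J=j)$ and $p_{x|j}={\sf Prob}(X=x|J=j)$, and define
\begin{gather*}
\omega_{j,\ell}=\sum_xp_{x|j}\,\rho_x^{\otimes\ell},\qquad\chi_\ell=\sum_jq_jS(\omega_{j,\ell}\|\bar\rho_\ell),\\
\Gamma_\ell=I(J:X)-\chi_\ell .
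\end{gather*}
Thus $\Gamma_\ell$ is the information about $J$ that is contained in $X$ but missing from $\ell$ copies. Data processing for the preparation $x\mapsto\rho_x^{\otimes\ell}$ gives $\Gamma_\ell\ge0$.

{\em Step 1: the bias is controlled by the information in one more copy.} We show that
\begin{equation}\label{eq:step1}
B_\ell^2\le2(\Gamma_\ell-\Gamma_{\ell+1}).
\end{equation}
This is a recoverability estimate of the kind proved in Refs.~\cite{junge,sutter} and used in Ref.~\cite{jhl}. We include a direct proof.

Fix $j$, and abbreviate $\omega=\omega_{j,\ell}$ and $\bar\rho=\bar\rho_\ell$. Measure the last of $\ell+1$ copies with the effects $(I+zO_j)/2$, where $z=\pm1$. On $\rho_x$, outcome $z$ has probability $h_x(z)=(1+z\theta_{x,j})/2$. Set
\[
\omega^z=\sum_xp_{x|j}h_x(z)\rho_x^{\otimes\ell},\qquad\bar\rho^{\,z}=\sum_xp_xh_x(z)\rho_x^{\otimes\ell},
\]
and define two probability vectors by
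\begin{align*}
\mu_z&=\tr\omega^z=\EE[h_X(z)\,|\,J=j],\\
\mu'_z&=\tr[\omega\,\mathcal T_{\bar\rho}(\bar\rho^{\,z})]=\EE[h_{X_\ell}(z)\,|\,J=j].
\end{align*}
For any $c_\pm>0$, the operator $Q=\sum_zc_z\bar\rho^{\,z}$ has the same support as $\bar\rho$. Apply data processing first to the measurement and then to the erasure of its outcome:
\begin{align*}
S(\omega_{j,\ell+1}\|\bar\rho_{\ell+1})&\ge\sum_zS(\omega^z\|\bar\rho^{\,z})\\
&=\sum_z\big[S(\omega^z\|c_z\bar\rho^{\,z})+\mu_z\log c_z\big]\\
&\ge S(\omega\|Q)+\sum_z\mu_z\log c_z .
\end{align*}
By Eq.~(\ref{eq:tangent}) on the support of $\bar\rho$,
\[
S(\omega\|Q)\ge S(\omega\|\bar\rho)-\sum_z(c_z-1)\mu'_z .
\]
The supremum of $\sum_z[\mu_z\log c_z-(c_z-1)\mu'_z]$ over $c_\pm>0$ equals $S(\bm\mu\|\bm\mu')$. Moreover, $\|\bm\mu-\bm\mu'\|_1=|\Delta_j|$, where $\Delta_j=\EE[\theta_{X,j}-\theta_{X_\ell,j}\,|\,J=j]$. Pinsker's inequality now yields
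\[
S(\omega_{j,\ell+1}\|\bar\rho_{\ell+1})-S(\omega_{j,\ell}\|\bar\rho_\ell)\ge\tfrac12\Delta_j^2 .
\]
Average over $j$ with weights $q_j$. Since $B_\ell=\sum_jq_j\Delta_j$, convexity of the square proves Eq.~(\ref{eq:step1}).

{\em Step 2: the missing information is controlled by the bias.} Data processing for the measurement~(\ref{eq:povm}) gives $\chi_\ell\ge I(J:X_\ell)$. A conditional Shannon entropy is at most the cross entropy of any prediction, so
\begin{align}
\Gamma_\ell&\le H(J|X_\ell)-H(J|X)\notag\\
&\le\EE\big[-\log w_{X_\ell,J}+\log w_{X,J}\big]\notag\\
&=\EE\,S(\bm w_X\|\bm w_{X_\ell})\le\lambda B_\ell .\label{eq:step2}
\end{align}
The last inequality is the hypothesis~(\ref{eq:stable}).

{\em Step 3: solving the recursion.} Equations~(\ref{eq:step1}) and~(\ref{eq:step2}) imply $\Gamma_\ell-\Gamma_{\ell+1}\ge\Gamma_\ell^2/(2\lambda^2)$. In particular, $\Gamma_\ell$ is nonincreasing. If $\Gamma_n>0$, then for all $\ell<n$,
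\[
\frac1{\Gamma_{\ell+1}}-\frac1{\Gamma_\ell}=\frac{\Gamma_\ell-\Gamma_{\ell+1}}{\Gamma_\ell\Gamma_{\ell+1}}\ge\frac1{2\lambda^2}.
\]
Summing gives $\Gamma_n\le2\lambda^2/n$, which also holds if $\Gamma_n=0$. A second use of Eq.~(\ref{eq:step1}) gives
\[
\sum_{\ell=n}^{2n-1}B_\ell^2\le2(\Gamma_n-\Gamma_{2n})\le\frac{4\lambda^2}{n}.
\]
One of these $n$ terms is at most $4\lambda^2/n^2$, as required. \qed

\section{Proof of Lemma 3}

Set $\lambda=\eta^{-1}\log m$, so that
\begin{equation}\label{eq:softmax}
\max_jr_j\le\Phi(\bm r)\le\max_jr_j+\eta .
\end{equation}

{\em Step 1: one round.} Fix a finite ensemble of finite-rank states, a full-rank state $\sigma$ on the model space, and $\beta>0$. We construct a measurement on at most $2n$ copies that outputs a full-rank state $\sigma'$ with
\begin{equation}\label{eq:round}
\EE\,V_{\beta/2}(\bm\theta_X,\sigma')\le\EE\,V_\beta(\bm\theta_X,\sigma)+\frac{4\lambda}{n}.
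\end{equation}

For each $x$, the minimum in Eq.~(\ref{eq:potential}) at $\bm\theta=\bm\theta_x$ is attained by compactness. Any minimizer $\tau_x$ has full rank. Indeed, mixing a singular state with a small weight $s$ of the maximally mixed state raises its entropy by an amount of order $s\log(1/s)$, while all other terms of the objective change by $O(s)$. Define
\[
\bm r_x=\bm\theta_x-\bm a(\tau_x),\qquad w_{x,j}=\frac{\ee^{\lambda r_{x,j}}}{\sum_{j'}\ee^{\lambda r_{x,j'}}},
\]
so that $\bm w_x=\nabla\Phi(\bm r_x)$. At $\tau_x$, the derivative of the objective vanishes in all traceless Hermitian directions. This means that
\begin{equation}\label{eq:gibbs}
\log\tau_x=\log\sigma+\beta\sum_jw_{x,j}A_j+\kappa_xI
\end{equation}
for some real $\kappa_x$.

Take two labels $x$ and $y$. By Eq.~(\ref{eq:gibbs}),
\begin{align*}
&S(\tau_x\|\tau_y)+S(\tau_y\|\tau_x)\\
&\quad=\tr[(\tau_x-\tau_y)(\log\tau_x-\log\tau_y)]\\
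&\quad=\beta\,(\bm w_x-\bm w_y)\cdot\big(\bm a(\tau_x)-\bm a(\tau_y)\big).
\end{align*}
In the same way, the definition of the weights gives
\begin{align*}
&S(\bm w_x\|\bm w_y)+S(\bm w_y\|\bm w_x)\\
&\quad=\lambda\,(\bm w_x-\bm w_y)\cdot(\bm r_x-\bm r_y).
\end{align*}
Divide these equations by $\beta$ and $\lambda$, respectively, and add them. The right-hand side becomes $(\bm w_x-\bm w_y)\cdot(\bm\theta_x-\bm\theta_y)$. Now put $(x,y)=(X,X_\ell)$ and take expectations. By the symmetry in Lemma~\ref{lem:bias}, the two orderings of each relative entropy have equal means, and the right-hand side has mean $2B_\ell$. This proves Eq.~(\ref{eq:identity}) for every $\ell\ge0$.

Both terms on the left of Eq.~(\ref{eq:identity}) are nonnegative, and the weights $\bm w_x$ do not depend on $\ell$. Hence condition~(\ref{eq:stable}) holds, and Lemma~\ref{lem:bias} provides an $\ell<2n$ with
\begin{equation}\label{eq:contract}
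\EE\,S(\tau_X\|\tau_{X_\ell})\le\beta B_\ell\le\frac{2\beta\lambda}{n}.
\end{equation}
This $\ell$ is determined by data known to the learner. We perform the measurement~(\ref{eq:povm}) on $\ell$ copies and output $\sigma'=\tau_{X_\ell}$. Using $\tau_X$ as a trial state in the new potential gives
\[
V_{\beta/2}(\bm\theta_X,\sigma')\le\Phi(\bm r_X)+\frac2\beta\,S(\tau_X\|\tau_{X_\ell}).
\]
Since $\Phi(\bm r_X)\le V_\beta(\bm\theta_X,\sigma)$, Eq.~(\ref{eq:contract}) implies Eq.~(\ref{eq:round}).

{\em Step 2: iteration for a known prior.} Let $\mathcal F$ be the set of finite-rank states that the model $(2\eta,K)$-fits, and consider any finitely supported prior on $\mathcal F$. Put $\beta_t=2^{T+1-t}\eta$ for $0\le t\le T$. Equation~(\ref{eq:Tn}) gives $K/\beta_0\le\eta$. By the definition of $\mathcal F$ and Eq.~(\ref{eq:softmax}),
\[
V_{\beta_0}(\bm\theta_X,\sigma_0)\le2\eta+\eta+\eta=4\eta .
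\]
For $t=0,\dots,T-1$, perform the round of Step~1 on fresh copies with parameters $\beta_t$ and $\sigma_t$, and call its output $\sigma_{t+1}$. As the ensemble, use the posterior distribution of $X$ given all earlier outcomes. These outcomes determine $\sigma_t$, so Eq.~(\ref{eq:round}) holds conditionally on them. Averaging over the outcomes and summing over $t$, we get
\begin{equation}\label{eq:final}
\EE\,V_{\beta_T}(\bm\theta_X,\sigma_T)\le4\eta+\frac{4T\lambda}{n}\le5\eta .
\end{equation}

We next relate the potential to the error. Both lists are signed, so $\|\bm\theta_X-\bm a(\tau)\|_\infty\le\Phi(\bm\theta_X-\bm a(\tau))$ for every state $\tau$. Also, by Pinsker's inequality,
\begin{align*}
\|\bm a(\tau)-\bm a(\sigma_T)\|_\infty&\le\sqrt{2S(\tau\|\sigma_T)}\\
&\le\frac{S(\tau\|\sigma_T)}{\beta_T}+\frac{\beta_T}{2}.
\end{align*}
Add the two bounds, minimize over $\tau$, and use $\beta_T=2\eta$:
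\[
\|\bm\theta_X-\bm a(\sigma_T)\|_\infty\le V_{\beta_T}(\bm\theta_X,\sigma_T)+\eta .
\]
Fix a finite $\eta$-net $Y$ of $[-1,1]^m$ in the maximum norm, independent of the prior, and output a point of $Y$ nearest to $\bm a(\sigma_T)$. By Eq.~(\ref{eq:final}), the expected error is at most $7\eta$. The whole procedure is a measurement on $N_1=2nT$ copies with outcomes in $Y$.

{\em Step 3: removing the prior.} For a measurement $\mathsf M=(\mathsf M_{\bm y})_{\bm y\in Y}$ on $N_1$ copies, define
\[
\mathcal R(\rho,\mathsf M)=\sum_{\bm y\in Y}\tr[\mathsf M_{\bm y}\rho^{\otimes N_1}]\,\|\bm y-\bm\theta(\rho)\|_\infty .
\]
Let $\mathcal G\subset\mathcal F$ be finite. Its states are supported on a common finite-dimensional subspace. The priors on $\mathcal G$ form a compact convex set, and so do the measurements on $N_1$ copies of that subspace. The average of $\mathcal R$ is affine in each of the two, so the minimax theorem allows us to exchange the maximum over priors with the minimum over measurements. By Step~2, a single measurement then has $\mathcal R(\rho,\mathsf M)\le7\eta$ for all $\rho\in\mathcal G$. Extend it arbitrarily to the full Hilbert space.

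On the full space, the measurements with outcomes in $Y$ form a weak-$*$ closed subset of a finite product of unit balls of bounded operators. This set is compact by the Banach--Alaoglu theorem. For each $\rho\in\mathcal F$, the condition $\mathcal R(\rho,\mathsf M)\le7\eta$ defines a closed subset, because $\rho^{\otimes N_1}$ is trace class. We have shown that any finitely many of these subsets intersect. Hence one measurement belongs to all of them.

Finally, let the model $(\eta,K)$-fit $\rho$. The normalized spectral truncations of $\rho$ converge to it in trace norm, so they eventually belong to $\mathcal F$. Since $\mathcal R(\cdot,\mathsf M)$ is continuous in trace norm, $\mathcal R(\rho,\mathsf M)\le7\eta$. \qed

\section{Proof of Theorem 1}

Let $\eta=\epsilon/60$, $m=4M$ and $K=k\log L$, with $L$ as in Lemma~\ref{lem:model}. One run of the protocol selects a model by Lemma~\ref{lem:model} and applies the corresponding measurement of Lemma~\ref{lem:learn} to fresh copies. The model fails to fit with probability at most $1/12$. If it fits, Markov's inequality shows that $\|\widehat{\bm\theta}-\bm\theta(\rho)\|_\infty>42\eta$ with probability at most $1/6$. Thus a run is accurate to $42\eta$ in all coordinates with probability at least $3/4$.

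Perform $\lceil8\log(1/\delta)\rceil$ independent runs. By Hoeffding's inequality, more than half of them are accurate in all coordinates, except with probability $\delta$. In that event, the median of every coordinate is accurate to $42\eta$. Combining real and imaginary parts gives $|\widehat C_i-C_\rho(\bm\alpha_i)|\le42\sqrt2\,\eta<\epsilon$ for all $i$.

Each run uses $O(T^2\epsilon^{-2}\log M)$ copies. Since $\log L\le2\log(R+\ee)+\log(300/\epsilon)$, we have
\[
2+K/\eta^2=O\big(k\log(R+\ee)/\epsilon^3\big).
\]
Together with $\Lambda\ge\log2$, this gives $T=O(\Lambda)$ and proves Eq.~(\ref{eq:main}). \qed

\section{Proof of Corollaries 1 and 2}

In both cases we give a fixed model that fits all the states considered. The proof of Theorem~\ref{thm} then applies, with $\eta=\epsilon/60$ and without Lemma~\ref{lem:model}.

For Corollary~\ref{cor:finite}, form a signed list from the observables and their negatives. Take $A_j=O_j$ and $\sigma_0=I/d$. The state $\tau=\rho$ satisfies Eq.~(\ref{eq:fit}) with $K=\log d$, so $T=O(\log[\log(\ee d)/\epsilon])$.

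For Corollary~\ref{cor:photon}, the points span a complex subspace of dimension at most $M$. After a passive linear transformation, which preserves the total photon number, all the displacements act on at most $M$ modes. Discard the other modes. Let $P$ project onto total photon number at most $L'=\lceil4E/\eta^2\rceil$. Its rank is at most $\binom{M+L'}{L'}\le(M+1)^{L'}$. By Markov's inequality, $1-\tr[P\rho]\le\eta^2/4$. For $\tau=P\rho P/\tr[P\rho]$, the gentle measurement lemma~\cite{watrous} gives
\[
\|\rho-\tau\|_1\le2\sqrt{1-\tr[P\rho]}\le\eta .
\]
Hence the model $A_j=PO_jP$, $\sigma_0=P/\tr P$ on the range of $P$ satisfies Eq.~(\ref{eq:fit}) with $K=L'\log(M+1)$. This gives $T=O(\log[(E+1)\log(\ee M)/\epsilon])$. \qed

\section{Proof of Proposition 1}

Choose an odd $q\ge3$ with $(q^k-1)/2\ge M$, and let $\mathcal Z=\{-(q-1)/2,\dots,(q-1)/2\}^k$. Pick nonzero $\bm s_1,\dots,\bm s_M\in\mathcal Z$ with $\bm s_i\ne\pm\bm s_{i'}$ for $i\ne i'$. The points $\bm\alpha_i=\bm s_i/(q\sqrt k)$ have norm at most $1/2$. Let $\rho_i$ be the mixture of the coherent states of amplitude $\pi\sqrt k\,\bm z$, for $\bm z\in\mathcal Z$, with probabilities
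\[
p_i(\bm z)=q^{-k}\big[1+6\epsilon\cos(2\pi\,\bm s_i\cdot\bm z/q)\big].
\]
Its characteristic function is
\[
C_{\rho_i}(\bm\alpha)=\ee^{-|\bm\alpha|^2/2}\sum_{\bm z}p_i(\bm z)\,\ee^{-2\pi\ii\sqrt k\,\bm z\cdot{\rm Re}\,\bm\alpha}.
\]
Since $p_i$ is even, $\rho_i$ has the reflection symmetry $C_{\rho_i}(-\bar{\bm\alpha})=C_{\rho_i}(\bm\alpha)$ of Ref.~\cite{wu}. Orthogonality of the characters of $\mathbb Z_q^k$ gives
\[
C_{\rho_i}(\bm\alpha_{i'})=3\epsilon\,\ee^{-|\bm\alpha_i|^2/2}\,\delta_{ii'} .
\]
As $3\ee^{-1/8}>2$, estimates of accuracy $\epsilon$ identify $i$.

Let $i$ be uniformly random. Any measurement on $N$ copies of $\rho_i$ can be simulated from $N$ samples of $p_i$. The relative entropy of $p_i$ to the uniform distribution is at most their $\chi^2$-divergence, which equals $18\epsilon^2$. The samples therefore have mutual information at most $18N\epsilon^2$ with $i$. By Fano's inequality, success probability $2/3$ requires
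\[
18N\epsilon^2\ge\tfrac23\log M-\log2,
\]
which is $\Omega(\log M)$ for $M\ge3$. If $M\le(3^k-1)/2$, take $q=3$. Each coherent state then has mean photon number $\pi^2k|\bm z|^2\le\pi^2k^2$. \qed

\section{Proof of Corollary 3}

The generator of $D(\bm\xi)$ is $|\bm\xi|(\hat b^\dagger-\hat b)$, where $\hat b$ is the annihilation operator of a single collective mode. This mode has mean photon number at most $E$. Using $|\ee^{\ii s}-1|\le|s|$, we obtain
\begin{equation}\label{eq:small}
\|(D(\bm\xi)-I)\sqrt\rho\|_2\le2|\bm\xi|\sqrt{E+1}.
\end{equation}
Equation~(\ref{eq:weyl}) and the Cauchy--Schwarz inequality then give
\begin{equation}\label{eq:lipschitz}
|C_\rho(\bm\alpha+\bm\xi)-C_\rho(\bm\alpha)|\le\big(|\bm\alpha|+2\sqrt{E+1}\big)|\bm\xi| .
\end{equation}

Next let $\bm\gamma=-\ii\bm\alpha\ne0$ and $\bm\xi=\ii s\bm\gamma/|\bm\gamma|$ with $s>0$. Conjugation by $D(\bm\xi)$ multiplies $D(\bm\gamma)$ by $\ee^{2\ii s|\bm\alpha|}$. By Eq.~(\ref{eq:small}), it changes the expectation value of any unitary by at most $4s\sqrt{E+1}$. Hence $|\ee^{2\ii s|\bm\alpha|}-1|\,|C_\rho(\bm\alpha)|\le4s\sqrt{E+1}$. Dividing by $s$ and letting $s\to0$ yields
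\begin{equation}\label{eq:decay}
|C_\rho(\bm\alpha)|\le2\sqrt{E+1}/|\bm\alpha| .
\end{equation}

Set $R=2\sqrt{E+1}/\epsilon$. For $|\bm\alpha|>R$, Eq.~(\ref{eq:decay}) allows us to output $\widehat C(\bm\alpha)=0$. Inside the ball of radius $R$, the function $C_\rho$ is $2R$-Lipschitz by Eq.~(\ref{eq:lipschitz}). By the standard volume bound, this ball contains an $\epsilon/(4R)$-net with $M\le(1+8R^2/\epsilon)^{2k}$ points. Apply Theorem~\ref{thm} to the net with accuracy $\epsilon/2$, and assign to each point of the ball the estimate at a nearest net point. With probability at least $1-\delta$, the error is at most $\epsilon$ everywhere. Substituting $\log M=O(k\log[(E+1)/\epsilon])$ and $\Lambda=O(\log[k\log(E+\ee)/\epsilon])$ into Eq.~(\ref{eq:main}) gives the stated number of copies. \qed

\end{document}
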